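\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\rP}{\mathrm P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Super-roughness of disjoint geodesics on a cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ground state of $k$ non-intersecting lines in Brownian last passage percolation on a cylinder of circumference $N$. We prove that the height function of the lines is diffusive along the axis, and we compute the diffusivity exactly as an average over the Jacobi unitary ensemble. At fixed density it is asymptotic to $c\,N^{-1}\log N$ with $c$ explicit, whereas a Gaussian free field has diffusivity of order $N^{-1}$. The extra logarithm is the finite-size form of the super-roughness predicted by Cardy and Ostlund and by Toner and DiVincenzo. The proof uses a two-layer Gibbs measure in the spirit of Barraquand, Corwin and Yang, in which each layer is a point of the positive Grassmannian. The covariance of two free energies turns out to be a derivative of the mean zero mode of this measure.
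\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Preface}
An array of non-crossing lines in the plane is the family of level lines of a height function. Without disorder such height functions typically converge to the Gaussian free field \cite{Ken}, and height differences at distance $r$ have variance of order $\log r$. For lines in a quenched random potential, the renormalization group analysis of \cite{CO,TD} predicts a different, \emph{super-rough} phase, with variance of order $(\log r)^2$. The predicted mechanism is that the disorder generates a random tilt of the surface, whose variance $\sigma(\ell)$ at scale $\ell$ grows like $\log\ell$ (see also \cite{HF}). Summing $\sigma$ over scales produces the squared logarithm.

The prediction concerns planar flux line arrays, crystal surfaces on disordered substrates, and dimer models with random weights. It is supported by simulations, both of ground states \cite{ZMS,RB} and at positive temperature \cite{ZLH,Per}. The replica method gives predictions for the free energy of the lines \cite{Kar,EK}, which was recently studied numerically in \cite{MSK}. On the rigorous side, Duits and Van Peski \cite{DVP} showed that the free energy of a gamma-disordered Aztec diamond has no phase transition, and found the fluctuation exponent of its turning points. Basu, Ganguly, Hammond and Hegde \cite{BGHH} found the exponents for the weight and width of $k$ disjoint geodesics. These results do not reach the height fluctuations in the bulk, and we know of no model in which the growth of $\sigma$ has been proved.

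A cylinder isolates $\sigma$. On a cylinder of circumference $N$ the height diffuses along the axis, with diffusivity proportional to $\sigma(N)/N$. Thus $N$ times the diffusivity stays bounded for a free field and should grow like $\log N$ in the super-rough phase. We prove this growth, with the exact constant, for the ground state of lines in a Brownian environment. Our limits are taken in a definite order: first the length of the cylinder and then its circumference tend to infinity. We do not prove the $(\log r)^2$ law for the two-point function in the plane.

For a single line, the same quantity is the diffusivity of the winding number of a polymer on a cylinder. It was studied by Brunet \cite{Bru} with replicas, and Gu and Komorowski \cite{GK1} expressed it through Brownian bridges. The survey \cite{GK2} explains how such diffusivities are used to detect anomalous fluctuations.

Our method has a parallel in the work of Barraquand, Corwin and Yang \cite{BCY} on a single polymer in a strip. They obtain its stationary measure as one layer of a two-layer Gibbs measure, and they integrate out the `zero mode', which is the relative position of the layers. We build a two-layer measure for $k$ lines and keep the zero mode, because its mean determines the fluctuations.

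\subsection{Disjoint geodesics on a cylinder}

\begin{definition}[Brownian last passage percolation on a cylinder]\label{def:model}
Fix $1\le k<N$, and let $B_1,\dots,B_N$ be independent two-sided standard Brownian motions indexed by $\Z/N\Z$. A \emph{configuration} is a $k$-element subset $I$ of $\{1,\dots,N\}$. A \emph{move} takes one element $j-1$ of $I$ to the site $j\notin I$, modulo $N$. A move from $N$ to $1$ is a \emph{crossing}.

A \emph{trajectory} $\Gamma$ from $I$ at time $s$ to $I'$ at time $t$ consists of moves $I=I_0\to\dots\to I_m=I'$ and times $s=t_0\le t_1\le\dots\le t_{m+1}=t$. Let $J(\Gamma)$ be its number of crossings, and put
\[
B(\Gamma)=\sum_{\ell=0}^m\sum_{j\in I_\ell}\big(B_j(t_{\ell+1})-B_j(t_\ell)\big),\qquad
G^a_{s,t}(I,I')=\max_\Gamma\big(B(\Gamma)-aJ(\Gamma)\big)\quad(a>0).
\]
A maximizer is called a \emph{ground state}. We fix arbitrary $I,I'$, write $G^a_T=G^a_{0,T}(I,I')$, and let $J_T$ be the number of crossings of any measurably chosen ground state on $[0,T]$.
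\end{definition}

Writing $|I|_1$ for the sum of the elements of $I$, we have
\begin{equation}\label{eq:moves}
m=NJ(\Gamma)+|I'|_1-|I|_1 .
\end{equation}
So the model is rotation invariant, with a cost $\kappa=a/N$ per move. The height function changes by one across each line, and $J_T$ is its increment along the axis between times $0$ and $T$. Exchanging lines and holes preserves $J_T$ and replaces $k$ by $N-k$. We therefore assume throughout that $k\le N/2$.

\begin{definition}[Jacobi ensemble]
We denote by $x_1,\dots,x_k\in[0,1]$ random variables with joint density proportional to
\begin{equation}\label{eq:jacobi}
\prod_{i<j}(x_i-x_j)^2\prod_{i=1}^k(1-x_i)^{N-2k}.
\end{equation}
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:main}
As $T\to\infty$, the variable $T^{-1/2}\big(J_T-k(N-k)T/a^2\big)$ converges in law to a centered Gaussian of variance $D$, and $\Var(J_T)/T\to D$, where
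\begin{equation}\label{eq:D}
D=\frac1{4a^2}\,\E\sum_{i=1}^k\frac{1-x_i}{\sqrt{x_i}} .
\end{equation}
Uniformly in $1\le k\le N/2$ and $a>0$,
\begin{equation}\label{eq:Dasym}
D=\frac{\sqrt{k(N-k)}}{2\pi a^2}\,\big(\log k+O(1)\big).
\end{equation}
In particular, if $N\to\infty$ with $k/N\to\rho\in(0,1/2]$ and a fixed cost $\kappa=a/N$ per move, then
\[
D\sim\frac{\sqrt{\rho(1-\rho)}}{2\pi\kappa^2}\cdot\frac{\log N}{N}.
\]
\end{theorem}

Since $J_T$ is the derivative of $-G^a_T$ in $a$, the theorem will follow from the joint fluctuations of the ground state energies at two costs.

\begin{theorem}\label{thm:cov}
For all $a,b>0$ we have $\E G_T^a/T\to k(N-k)/a$, and
\begin{equation}\label{eq:C}
\lim_{T\to\infty}\frac{\Cov(G^a_T,G^b_T)}{T}=\E\sum_{i=1}^k\frac{(a+b)\,x_i}{\sqrt{(a-b)^2+4ab\,x_i}} .
\end{equation}
\end{theorem}

For $k=1$, formula \eqref{eq:D} reads $D=\sqrt\pi\,(N-1)\Gamma(N)/\big(4a^2\Gamma(N+\frac12)\big)$. For $N=2$ this gives $1/(3a^2)$, which can be checked by hand. In that case the line switches sites at the successive extrema of $B_1-B_2$ that are separated by a rise or fall of at least $a$. These form a renewal process whose gaps have mean $a^2/2$ and variance $a^4/6$, and every second switch is a crossing.

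\subsection{Universality}
This subsection is heuristic and is not used later. By Theorem \ref{thm:cov}, the ground state energy per unit area is $\rho(1-\rho)/\kappa$. Its Legendre transform in $\kappa$ is $2\sqrt{\rho(1-\rho)j}$, where $j$ is the flux of lines. The Hessian of this function in $(\rho,j)$ shows that the surface becomes isotropic, after a shear, when time is multiplied by $v=2\sqrt{\rho(1-\rho)}/\kappa^2$. In these units Theorem \ref{thm:main} says that
\[
\sigma(N)=\frac{ND}{v}\sim\frac{\log N}{4\pi},
\]
independently of $\rho$ and $\kappa$. A planar field with spectrum $\sigma(1/|p|)/|p|^2$ has increments of variance $(\log r)^2/(8\pi^2)$. For the phase $2\pi h$ attached to the height $h$, this corresponds to the amplitude $1/2$. That is close to the zero temperature numerical estimates discussed in \cite{Per}.

\subsection{Two-layer Gibbs measures}
We first work at positive temperature, where the partition functions of $k$ lines are the Pl\"ucker coordinates of a $k$-plane $V$. We show that $V$ has a stationary law $e^{-W}\omega$. Here $W$ and $\omega$ are the superpotential and volume form of the Grassmannian from Marsh and Rietsch \cite{MR}. We also show that $V$ has a Burke property: it turns the input noise into an output noise of the same law. For one line this property is due to O'Connell and Yor \cite{OY}. A stationary model for several lines in the whole plane was given in \cite{BLD1}.

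The second layer is a plane $\widetilde V$ with cost $b$, driven by the output noise. The pair $(V,\widetilde V)$ has Gibbs weight $e^{-W(V)-W(\widetilde V)}$, and it encodes the planes with costs $a$ and $b$ in a common environment. For $k=1$, an encoding of this kind is the periodic Pitman transform of Corwin, Gu and Sorensen \cite{CGS}.

The zero mode of the pair is $\log\cT$, where $\cT$ is the partition function of $k$ disjoint paths that run through both layers. For $k=1$, it has the form of the exponential sum that reweights the two random walks in \cite{BCY}. Three facts then give the theorems.
\begin{enumerate}
\item The Gibbs energy $W$ is also the growth rate of the free energy. Time correlations therefore become derivatives of the Gibbs measure, and the covariance is $(\partial_a+\partial_b)\E\log\cT-k$. A formula of similar shape for the variance of a single polymer was derived non-rigorously in \cite{BLD2}.
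\item At zero temperature the layers are uniform Young tableaux of rectangular shape. The Littlewood--Richardson rule expresses the zero mode through the ensemble \eqref{eq:jacobi}.
\item The logarithm in \eqref{eq:Dasym} comes from the hard edge of that ensemble at $x=0$.
\end{enumerate}

\subsection{Extensions of the method}
The covariance identity (Proposition \ref{prop:cov}) holds at every temperature. To obtain super-roughness at positive temperature one would need the large $N$ behavior of $\E\log\cT$ near $a=b$, which we have not determined. The planar two-point function would require control of times $T\le N$, where the error term in that identity is too large.

\subsection{Outline of the paper}
Section \ref{sec:stat} constructs the stationary measure of one layer. Section \ref{sec:two} adds the second layer and proves the covariance identity. Section \ref{sec:zero} takes the zero temperature limit and proves Theorem \ref{thm:cov}. Section \ref{sec:D} proves Theorem \ref{thm:main}.

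\subsection*{Notation}
We write $\|X\|$ for the standard deviation of a random variable and $\|X\|_2$ for its $L^2$ norm. The symbol $\circ\,dB$ denotes Stratonovich integration. Except in Section \ref{sec:asym}, $N$ and $k$ are fixed and constants may depend on them.

\section{Stationary measure for non-intersecting polymers}\label{sec:stat}

We define the positive temperature model in Section \ref{sec:planes} and give coordinates on its state space in Section \ref{sec:network}. The main result of this section, Proposition \ref{prop:burke}, is proved in Section \ref{sec:burke}.

\subsection{Polymers and positive planes}\label{sec:planes}
For $a\in\R$, a sequence $f:\Z\to\R$ is \emph{$a$-twisted} if $f(j+N)=(-1)^{k-1}e^af(j)$ for all $j$. Such sequences form an $N$-dimensional space, which is preserved by the linear equation
\begin{equation}\label{eq:sde}
df(j)=f(j-1)\,dt+f(j)\circ dB_j .
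\end{equation}
Let $V$ be a $k$-dimensional subspace with basis $f_1,\dots,f_k$, and put $v_j=(f_1(j),\dots,f_k(j))$. For a set $I$ of $k$ integers, let $[I]$ be the determinant of the vectors $v_j$, $j\in I$, in increasing order.

\begin{definition}
The plane $V$ is \emph{positive} if, for some basis, $[I]>0$ for all configurations $I$. We denote the set of positive planes by $\cG^a$, and we put
\[
\Delta_j=[j,\dots,j+k-1],\qquad c(j)=\frac{[j-1,j+1,\dots,j+k-1]}{\Delta_j},\qquad W=\sum_{j=1}^Nc(j).
\]
\end{definition}

The sign in the twist ensures that $[I]>0$ whenever $I$ lies in $N$ consecutive integers. The coefficients $c(j)$ are $N$-periodic and do not depend on the basis.

Let the basis evolve by \eqref{eq:sde}. Differentiating the minors and iterating gives
\begin{equation}\label{eq:FK}
[I'](t)=\sum_IZ_{s,t}(I,I')\,[I](s),\qquad Z_{s,t}(I,I')=\sum\int e^{B(\Gamma)-aJ(\Gamma)}\,dt_1\cdots dt_m ,
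\end{equation}
where the last sum is over sequences of moves from $I$ to $I'$. All entries of $Z_{s,t}$ are positive for $s<t$, so the flow preserves $\cG^a$. Moreover
\begin{equation}\label{eq:growth}
d\sum_{j=1}^N\log\Delta_j=W\,dt+k\sum_{j=1}^NdB_j .
\end{equation}

We will use the three-term Pl\"ucker relation
\begin{equation}\label{eq:plucker}
[\alpha\gamma][\beta\delta]=[\alpha\beta][\gamma\delta]+[\alpha\delta][\beta\gamma],\qquad\alpha<\beta<\gamma<\delta ,
\end{equation}
in which a common set of $k-2$ further indices is understood in each bracket.

\subsection{Network coordinates}\label{sec:network}

\begin{definition}\label{def:network}
Let $\tau=e^a$. Consider the vertices $(i,j)$ with $1\le i\le k$ and $i\le j\le N-k+i$, where row $i=1$ is on top. Give them weights $y_{ij}>0$ whose product along each row is $\tau$. A path steps right, from $(i,j)$ to $(i,j+1)$, or up, from $(i,j)$ to $(i-1,j)$. Its weight is the product of its vertex weights.

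Let $H(j',j)$ be the total weight of paths from the bottom vertex of column $j$ to the top vertex of column $j'$. Let $V(y)$ be the span of the first $k$ columns of the $N\times N$ matrix $H$, extended to $a$-twisted sequences. Put $z_i(j)=y_{ii}\cdots y_{ij}$, with $z_i(j)=\tau$ for $j\ge N-k+i$. The remaining $k(N-k)$ variables, with $i\le j<N-k+i$, are called \emph{free}, and $\omega=\prod dz/z$ is the product over them.
\end{definition}

The first three parts of the next lemma are known \cite{Pos,MR}. We include a proof to fix conventions.

\begin{lemma}\label{lem:chart}
\begin{enumerate}
\item The map $y\mapsto V(y)$ is a bijection onto $\cG^a$.
\item Let $g$ be an invertible linear map of the $a$-twisted sequences, with $V,gV\in\cG^a$. Its Jacobian at $V$ with respect to $\omega$ is $|\det g|^k\prod_{j=1}^N\Delta_j(V)/\Delta_j(gV)$.
\item With the sums taken over all terms in which both variables are free,
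\begin{equation}\label{eq:W}
W=\frac1{z_k(k)}+\frac{z_1(N-k)}{\tau}+\sum\frac{z_i(j-1)}{z_i(j)}+\sum\frac{z_{i+1}(j+1)}{z_i(j)} .
\end{equation}
\item If $I'\to I$ is a move from $j-1$ to $j$ with $2\le j\le N$, then $[I']\le c(j)[I]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Lindstr\"om--Gessel--Viennot lemma, the minor $[I]$ of $V(y)$ is the total weight of $k$ disjoint paths from the vertices $(r,r)$ to the tops of the columns in $I$. Such paths exist for every $I$, so $V(y)\in\cG^a$. For $i\le j\le N-k+i$, put
\[
M_i(j)=[j-i+1,\dots,j,\;N-k+i+1,\dots,N],\qquad M_0=[N-k+1,\dots,N].
\]
For these minors the paths are forced, and $M_i(j)=\tau^{k-i}z_1(j)\cdots z_i(j)$. The free variables are therefore $z_i(j)=\tau M_i(j)/M_{i-1}(j)$.

Now take any $V\in\cG^a$, and choose the basis in which $v_{N-k+1},\dots,v_N$ are the unit vectors. Fix $j\le N-k$ and the vectors to the right of $v_j$. Then $M_i(j+i-1)$ is a linear function of the first $i$ coordinates of $v_j$, and the coefficient of the $i$-th coordinate is $\pm M_{i-1}(j+i-1)$. So the minors $M$ determine $V$, which proves (1). The resulting triangular Jacobian telescopes:
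\[
\omega=\prod_{j=1}^{N-k}\prod_{i=1}^k\frac{dM_i(j+i-1)}{M_i(j+i-1)}=\frac{dv_1\cdots dv_{N-k}}{\prod_{i<k}M_i(i)\prod_{j\le N-k}\Delta_j}.
\]
Up to a constant, the denominator is $\Delta_1\cdots\Delta_N$. Hence $\omega$ is proportional to the quotient of the $GL_k$-invariant measure $dv_1\cdots dv_N/|\Delta_1\cdots\Delta_N|$ by Haar measure. This gives (2).

For (3), we have directly $c(1)=1/z_k(k)$ and $c(N-k+1)=z_1(N-k)/\tau$. For $2\le j\le N-k$, put
\[
C_i=[j-1,j+1,\dots,j+i-1,\;N-k+i+1,\dots,N]\big/M_i(j+i-1),\qquad C_0=0 .
\]
Relation \eqref{eq:plucker} with indices $j-1,\,j,\,j+i-1,\,N-k+i$ gives $C_i-C_{i-1}=z_i(j+i-2)/z_i(j+i-1)$, the case $i=1$ being immediate. As $C_k=c(j)$, these values of $j$ produce the first sum in \eqref{eq:W}. For $1\le i<k$, put
\[
C'_j=[j-i+1,\dots,j,\;N-k+i,\;N-k+i+2,\dots,N]\big/M_i(j),\qquad C'_{N-k+i}=0 .
\]
Relation \eqref{eq:plucker} with indices $j-i+1,\,j+1,\,N-k+i,\,N-k+i+1$ gives $C'_j-C'_{j+1}=z_{i+1}(j+1)/z_i(j)$. As $C'_i=c(N-k+i+1)$, this produces the second sum.

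For (4), use the twist to regard $K=I\setminus\{j\}$ as a subset of $\{j+1,\dots,j+N-2\}$. By \eqref{eq:plucker}, the ratio $[j-1,K]/[j,K]$ increases when an element of $K$ is replaced by a smaller one. It is therefore largest at $K=\{j+1,\dots,j+k-1\}$, where it equals $c(j)$.
\end{proof}

Each free variable is linked to both $1$ and $\tau$ by a chain of terms in \eqref{eq:W}. Hence, for every $q>0$, the function $e^{-qW}$ decays at least exponentially in $\log z$.

\begin{definition}[One-layer Gibbs measure]
Let $\rP^a_q$ be the probability measure on $\cG^a$ proportional to $e^{-qW}\omega$. We write $\rP^a=\rP^a_1$ and $\mathcal Z(a)=\int e^{-W}\omega$.
\end{definition}

Two symmetries will be useful. First, $\rP^a$ is invariant under the shift $j\mapsto j+1$, by Lemma \ref{lem:chart}(2). Second, the \emph{gauge map} $f(j)\mapsto q^{-j}f(j)$ preserves $\omega$ and multiplies $W$ by $q$. It therefore sends $\rP^a_q$ to $\rP^{a-N\log q}$, and
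\begin{equation}\label{eq:meanW}
\int e^{-qW}\omega=\mathcal Z(a-N\log q),\qquad \E_{\rP^a}W=N(\log\mathcal Z)'(a).
\end{equation}

\subsection{Stationarity and the Burke property}\label{sec:burke}

\begin{proposition}\label{prop:burke}
Let $V_0$ have law $\rP^a$, independently of $B$, and let it evolve by \eqref{eq:sde}. Then $V_t$ has law $\rP^a$. Moreover, the processes
\begin{equation}\label{eq:dual}
\check B_j(s)=B_j(s)-\int_0^s\big(c(j+1)-c(j)\big)(V_u)\,du,\qquad 0\le s\le t,\quad 1\le j\le N,
\end{equation}
are independent standard Brownian motions, and they are independent of $V_t$.
\end{proposition}

\begin{proof}
Let $\partial_j$ be the vector field that rescales $v_i$ for $i\equiv j$ modulo $N$. Let $\mathsf S$ be the vector field $\dot v_j=v_{j-1}$. Then \eqref{eq:sde} reads $dV=\mathsf S\,dt+\sum_j\partial_j\circ dB_j$. The function $c(j)$ has degree $1$ in $v_{j-1}$, degree $-1$ in $v_j$, and degree $0$ in the other vectors. Hence
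\begin{equation}\label{eq:dW}
\partial_jW=c(j+1)-c(j),\qquad\sum_j\partial_j^2W=2W .
\end{equation}
Expand $v_{j-1}$ in the basis $v_j,\dots,v_{j+k-1}$:
\begin{equation}\label{eq:rec}
v_{j-1}=c(j)v_j-c_2(j)v_{j+1}+\dots+(-1)^{k-1}c_k(j)v_{j+k-1}.
\end{equation}
Then
\[
\mathsf Sc(j)=\frac{[j-2,j+1,\dots]+[j-1,j,j+2,\dots]}{\Delta_j}-c(j)^2=c(j-1)c(j)-c_2(j-1)+c_2(j)-c(j)^2 .
\]
For $k=1$ the second bracket is absent and $c_2=0$. Summing over $j$ gives
\begin{equation}\label{eq:SW}
\mathsf SW=-\tfrac12\sum_j(\partial_jW)^2 .
\end{equation}

The flow of \eqref{eq:sde} up to time $t$ has determinant $\exp\sum_jB_j(t)$. By Lemma \ref{lem:chart}(2) and \eqref{eq:growth}, its Jacobian with respect to $\omega$ is $\exp(-\int_0^tW)$.

For $U_0\in\cG^a$, let $U_s$ solve the equation backward from time $t$. Thus $dU=-\mathsf S\,ds-\sum_j\partial_j\circ d\beta_j$ with $\beta(s)=B(t)-B(t-s)$. Let $\zeta$ be the exit time of $U$ from $\cG^a$. The flow maps $\cG^a$ onto the set of $U_0$ with $\zeta>t$. Changing variables from $V_0$ to $V_t=U_0$ at fixed $B$, we find that the law of $(V_t,B)$ has density $\mathcal M_t$ with respect to $\rP^a\otimes\text{Wiener}$, where
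\[
\mathcal M_s=\mathbf 1_{\zeta>s}\exp\Big(W(U_0)-W(U_s)+\int_0^sW(U_u)\,du\Big).
\]
By It\^o's formula, \eqref{eq:dW} and \eqref{eq:SW},
\[
\mathcal M_s=\mathbf 1_{\zeta>s}\exp\Big(\sum_j\int_0^s\partial_jW\,d\beta_j-\frac12\sum_j\int_0^s(\partial_jW)^2du\Big).
\]
For each $U_0$ this is a nonnegative supermartingale starting at $1$. The total mass of the density is one, so $\E \mathcal M_t=1$ for $\rP^a$-almost every $U_0$. Thus $V_t$ has law $\rP^a$. Given $V_t$, Girsanov's theorem shows that the processes $\beta_j-\int\partial_jW\,du$ are independent Brownian motions. They are the time reversals of \eqref{eq:dual}.
\end{proof}

Proposition \ref{prop:burke} gives a stationary solution $(V^a_t)_{t\in\R}$. The matrices $Z_{n,n+1}$ are independent, identically distributed and strictly positive, so they contract Hilbert's projective metric \cite{Bir}. Consequently, as $s\to-\infty$, the image of the nonnegative cone under the evolution \eqref{eq:FK} from $s$ to $t$ shrinks almost surely to a single ray. That ray must be the Pl\"ucker vector of $V_t^a$.

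In particular, $V^a_t=V^a_t[B]$ is a function of the increments of $B$ before time $t$. This defines the stationary planes for all values of $a$ on one probability space.

\section{Two-layer Gibbs measure}\label{sec:two}

Fix $a\ne b$, and write $V=V^a[B]$ and $V'=V^b[B]$. Let $\check B$ be the two-sided output noise \eqref{eq:dual} of $V$. We construct the second layer in Section \ref{sec:second}, compute the zero mode in Section \ref{sec:zeromode}, and prove the covariance identity in Section \ref{sec:covid}.

\subsection{The second layer}\label{sec:second}
For $V\in\cG^a$, the recurrence \eqref{eq:rec} defines the operator
\[
(\cL_Vf)(j)=f(j-k)-c(j-k+1)f(j-k+1)+\dots+(-1)^kc_k(j-k+1)f(j).
\]
Its coefficients are periodic and its extreme coefficients do not vanish. Its kernel, among all sequences, is $V$. As $a\ne b$, it is therefore invertible on the $b$-twisted sequences.

\begin{lemma}\label{lem:lax}
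If $f$ solves \eqref{eq:sde}, then $\tilde f=\cL_{V_t}f$ solves $d\tilde f(j)=\tilde f(j-1)\,dt+\tilde f(j)\circ d\check B_{j-k}$.
\end{lemma}

\begin{proof}
The difference of the two sides is a linear combination of $f(j-k-1),\dots,f(j)$, with coefficients that do not depend on $f$. The coefficient of $f(j-k-1)$ is $dt-dt=0$. The coefficient of $f(j-k)$ is
\[
dB_{j-k}-c(j-k+1)\,dt+c(j-k)\,dt-d\check B_{j-k}=0 .
\]
The remaining combination of $f(j-k+1),\dots,f(j)$ vanishes for $f\in V$. Since $\Delta_{j-k+1}\neq0$, all of its coefficients vanish.
\end{proof}

\begin{proposition}\label{prop:two}
The plane $\widetilde V_t=\cL_{V_t}V'_t$ is the stationary plane in $\cG^b$ driven by $(\check B_{j-k})_j$. In particular:
\begin{enumerate}
\item the processes $\widetilde V$ and $V'$ have the same law;
\item $\widetilde V_t$ is independent of $V_s$ whenever $s\ge t$;
\item for every $q>0$, the map $(V,\widetilde V)\mapsto\cL_V^{-1}\widetilde V$ sends the two-layer Gibbs measure $\rP^a_q\otimes\rP^b_q$ to $\rP^b_q$.
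\end{enumerate}
\end{proposition}

\begin{proof}
Fix $t$. Let $Y_s$ and $\check Y_s$ be the matrices that evolve the Pl\"ucker vectors of $b$-twisted planes from time $s$ to time $t$, for the noises $B$ and $(\check B_{j-k})_j$ respectively. Normalize both to have norm one. Let $L_s$ be the $k$-th exterior power of $\cL_{V_s}$ on $b$-twisted sequences. By Lemma \ref{lem:lax}, $\check Y_s$ is a multiple of $L_tY_sL_s^{-1}$. The laws of $L_s^{\pm1}$ do not depend on $s$, so the multiple is tight.

As $s\to-\infty$, the columns of $Y_s$ approach the line of $V'_t$. Hence the columns of $\check Y_s$ approach the line of $\widetilde V_t$ in probability. But they also approach the line of the stationary plane for the output noise, and $\check Y_s$ has norm one. So the two lines agree.

Statements (1) and (2) now follow from Proposition \ref{prop:burke}. They imply (3) for $q=1$, and this holds for all real $a\ne b$. The gauge map intertwines the operators $\cL_V$ up to a constant factor, which gives (3) for all $q$.
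\end{proof}

\subsection{The zero mode}\label{sec:zeromode}
For $(V,\widetilde V)\in\cG^a\times\cG^b$ and $V'=\cL_V^{-1}\widetilde V$, put
\[
R_j=\left|\frac{\Delta_j(\cL_VV')}{\Delta_j(V')}\right|,\qquad r=\sum_{j=1}^N\log R_j .
\]
In the numerator, $\cL_V$ is applied to the basis used in the denominator. So $R_j$ does not depend on that basis.

Let $H$ and $\widetilde H$ be the matrices of $V$ and $\widetilde V$ from Definition \ref{def:network}, and put
\begin{equation}\label{eq:T}
\cT=\det\big[(H\widetilde H)(N-k+i,j)\big]_{i,j=1}^k .
\end{equation}
This is the partition function of $k$ disjoint paths that run through the network of $\widetilde V$ and then through the network of $V$.

\begin{lemma}\label{lem:R}
We have $R_{N-k+1}=|e^a-e^b|^k/\cT$.
\end{lemma}

\begin{proof}
Write $\cL=\cL_V$. Let $u_j\in V$ be the element that vanishes at $j-k+1,\dots,j-1$ and equals $(-1)^{k-1}$ at $j-k$. For any sequence $f$, let $f^{[j]}\in V$ agree with $f$ on $\{j-k+1,\dots,j\}$. Comparing values on $\{j-k,\dots,j-1\}$ gives
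\begin{equation}\label{eq:voc}
f^{[j]}-f^{[j-1]}=(-1)^k(\cL f)(j)\,u_j .
\end{equation}

We claim that $u_j(m)=H(m,j)$ for $1\le j\le N$ and $N-k<m\le N$.

For $j\le k$, column $j$ of $H$ lies in $V$ and is supported on $\{j,\dots,N-k+j\}$. It equals $\tau$ at $N-k+j$. By the twist, it is $u_j$.

For $j>k$, we use that $H$ is a product of $k$ transfer matrices, one for each row. The inverse of each is lower bidiagonal, with subdiagonal entries $-1$ along that row. For $m>k$, row $m$ of $H^{-1}$ is therefore supported on $\{m-k,\dots,m\}$, and its entry at $m-k$ is $(-1)^k$. This row annihilates $V$, so it is the functional $f\mapsto(-1)^k(\cL f)(m)$. Applying \eqref{eq:voc} to $f=H(\cdot,j)$, for which $f^{[j-1]}=0$, gives $f^{[N]}=u_j$. This proves the claim.

If $f$ is $b$-twisted then $f^{[0]}=e^{a-b}f^{[N]}$. Summing \eqref{eq:voc} over $1\le j\le N$ yields
\[
(1-e^{a-b})f(m)=(-1)^k\sum_{j=1}^NH(m,j)(\cL f)(j),\qquad N-k<m\le N .
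\]
Let $\cL f$ range over the first $k$ columns of $\widetilde H$ and take determinants. This gives $|1-e^{a-b}|^k\,|\Delta_{N-k+1}(V')|=\cT$. In the same basis, $\Delta_{N-k+1}(\widetilde V)=e^{kb}$.
\end{proof}

\subsection{The covariance identity}\label{sec:covid}
Define the stationary free energy by
\[
F^a_t=\frac1N\sum_{j=1}^N\log\frac{\Delta_j(V_t^a)}{\Delta_j(V^a_0)},
\]
where the basis evolves by \eqref{eq:sde}. In the next statement, $\cT$ is taken under $\rP^a\otimes\rP^b$.

\begin{proposition}\label{prop:cov}
For $a\neq b$ and $t>0$, we have $\E F^a_t=t(\log\mathcal Z)'(a)$ and
\[
\Big|\Cov(F^a_t,F^b_t)-t\big((\partial_a+\partial_b)\E\log\cT-k\big)\Big|\le\|\log\cT\|\,\big(\|F^a_t\|+\|F^b_t\|\big).
\]
\end{proposition}

\begin{proof}
Let $A_t$, $A'_t$ and $\widetilde A_t$ be the integrals of $W$ over $[0,t]$ along $V$, $V'$ and $\widetilde V$. By \eqref{eq:growth},
\[
NF^a_t=A_t+k\sum_jB_j(t),
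\]
so the formula for the mean follows from \eqref{eq:meanW}. The planes depend only on the differences of the $B_j$, which are independent of $\sum_jB_j$. Hence
\begin{equation}\label{eq:c1}
\Cov(F^a_t,F^b_t)=\frac{k^2t}{N}+\frac{\Cov(A_t,A'_t)}{N^2},\qquad\|A_t\|\le N\|F^a_t\|,\qquad\|A'_t\|\le N\|F^b_t\| .
\end{equation}
Since $\sum_j\check B_j=\sum_jB_j$, Lemma \ref{lem:lax} and \eqref{eq:growth} give
\begin{equation}\label{eq:c2}
\widetilde A_t=A'_t+r_t-r_0,\qquad\text{where }r_t=r(V_t,\widetilde V_t).
\end{equation}
All these variables are square integrable, because $W$ has exponential moments and the tails in the coordinates $\log z$ are at most exponential.

Let $\cE_t=W(V_t)+W(\widetilde V_t)$ be the energy of the two layers. Apply Proposition \ref{prop:two}(3) to a bounded function $\varphi$ and differentiate at $q=1$. This gives
\[
\Cov(\cE_0,\varphi(V'_0))=\Cov(W(V'_0),\varphi(V_0')),
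\]
which extends to all square integrable $\varphi$. The conditional expectation of $A'_s$ given the noise before time $0$ is a function of $V'_0$. Using also Proposition \ref{prop:two}(1), we get
\[
\Cov(\cE_0,A'_s)=\Cov(W(V'_0),A'_s)=\Cov(W(\widetilde V_0),\widetilde A_s).
\]
Subtracting this from $\Cov(\cE_0,\widetilde A_s)$ and using \eqref{eq:c2} leaves
\[
\Cov(W(V_0),\widetilde A_s)=\Cov(\cE_0,r_s-r_0).
\]
By Proposition \ref{prop:two}(2) and stationarity,
\[
\Cov(A_t,\widetilde A_t)=\int_0^t\Cov(W(V_0),\widetilde A_s)\,ds=-t\Cov(\cE_0,r_0)+\Cov(A_t+\widetilde A_t,r_t).
\]
A second use of \eqref{eq:c2} gives the exact identity
\begin{equation}\label{eq:c3}
\Cov(A_t,A'_t)=-t\Cov(\cE_0,r_0)+\Cov(\widetilde A_t,r_t)+\Cov(A_t,r_0).
\end{equation}
By shift invariance the $R_j$ are identically distributed, so $\|r\|\le N\|\log\cT\|$. The last two terms in \eqref{eq:c3} are therefore bounded by $N^2\|\log\cT\|(\|F^a_t\|+\|F_t^b\|)$.

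It remains to compute the first term. We have $-\Cov(\cE_0,r_0)=\partial_q\E_qr$ at $q=1$, where $\E_q$ is the expectation under $\rP^a_q\otimes\rP^b_q$. The gauge map multiplies each $R_j$ by $q^{k^2}$. So Lemma \ref{lem:R} gives
\[
\E_qr=-Nk^2\log q+N\varrho(a-N\log q,\,b-N\log q),\qquad\varrho(a,b)=k\log|e^a-e^b|-\E\log\cT .
\]
Therefore
\[
-\Cov(\cE_0,r_0)=-Nk^2+N^2\big((\partial_a+\partial_b)\E\log\cT-k\big).
\]
Inserting this into \eqref{eq:c3} and \eqref{eq:c1} completes the proof.
\end{proof}

\section{Zero temperature limit}\label{sec:zero}

We show in Section \ref{sec:regen} that the long time limits in our theorems exist. In Section \ref{sec:law} we find the limiting law of the zero mode. Theorem \ref{thm:cov} is proved in Section \ref{sec:proofcov}.

\subsection{Regeneration}\label{sec:regen}
We begin with two elementary bounds. First, any configuration can be reached from any other with at most $k$ crossings. So changing the endpoints changes $G^a_{s,t}$ by at most $2ka$.

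Second, let $K$ be the $\frac13$-H\"older constant of $B$ on a time interval of length at most one. A trajectory with $m$ moves on that interval has $|B(\Gamma)|\le kK(m+1)^{2/3}$. In view of \eqref{eq:moves}, the maximum in Definition \ref{def:model} is attained, and it has all moments, locally uniformly in $a>0$.

\begin{lemma}\label{lem:regen}
The limits $\Lambda(a)=\lim_T\E G^a_T/T$ and $\mathcal C(a,b)=\lim_T\Cov(G^a_T,G^b_T)/T$ exist and are continuous. For $T\ge1$, the ratios are bounded locally uniformly in $a,b>0$. For almost every $a$,
\[
T^{-1/2}\big(J_T+\Lambda'(a)T\big)\Longrightarrow\mathcal N(0,D),\qquad\Var(J_T)/T\to D,
\]
where
\begin{equation}\label{eq:Dlimit}
D=\lim_{b\to a}\frac{\mathcal C(a,a)+\mathcal C(b,b)-2\,\mathcal C(a,b)}{(a-b)^2}.
\end{equation}
\end{lemma}

\begin{proof}
By Brownian scaling, we may restrict the costs to an interval $[1,a_*]$ with $a_*$ arbitrary. Let $I_*=\{1,\dots,k\}$, and let $\theta$ be a large constant. Call $[n,n+1]$ \emph{good} if
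\[
\big|B_j(t)-B_j(n)-\theta(t-n)\mathbf 1_{j\in I_*}\big|\le\frac1{4N}\qquad\text{for all }1\le j\le N\text{ and }t\in[n,n+1].
\]
This event has positive probability. Call an odd integer $u$ a \emph{regeneration time} if $[u-1,u]$ and $[u,u+1]$ are both good.

On $[u-1,u+1]$ the noise is then a linear drift on $I_*$ plus an error of size at most $1/(2N)$. Summing by parts, the error contributes endpoint terms plus at most $1/N$ per move. By \eqref{eq:moves}, each move costs $a/N\ge1/N$. So a trajectory that avoids $I_*$ during one of the two good intervals collects at most $\theta(k-1)+C$ there. Moving to $I_*$ at once and leaving at the end collects at least $\theta k-C$. Here $C$ does not depend on $\theta$.

For $\theta>2C$, every ground state therefore visits $I_*$ in both intervals. The same bound shows that it is optimal to stay at $I_*$ between the two visits. Hence, for all $a\in[1,a_*]$,
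\[
G^a_{s,t}(I,I')=G^a_{s,u}(I,I_*)+G^a_{u,t}(I_*,I'),\qquad s+1\le u\le t-1 .
\]

Let $u_1<u_2<\cdots$ be the positive regeneration times. Put $\ell_i=u_{i+1}-u_i$ and $X_i(a)=G^a_{u_i,u_{i+1}}(I_*,I_*)$. The pairs $(\ell_i,X_i)$ are independent and identically distributed. Each $X_i$ is convex in $a$, and both $\ell_i$ and $\sup_a|X_i(a)|$ have all moments. Up to two convex end terms, whose moments are bounded uniformly in $T$, the energy $G^a_T$ is the sum of the $X_i(a)$ over the blocks completed by time $T$.

The renewal--reward theorem \cite[Chapter 4]{Gut} gives a central limit theorem for such sums, together with the asymptotics of their means and variances. With $\bar X(a)=X_1(a)-\Lambda(a)\ell_1$, it yields
\[
\Lambda(a)=\frac{\E X_1(a)}{\E\ell_1},\qquad\mathcal C(a,b)=\frac{\E[\bar X(a)\bar X(b)]}{\E\ell_1}.
\]
This proves the first assertions.

By convexity and Fubini's theorem, for almost every $a$ the function $X_1$ is almost surely differentiable at $a$. The number $-J_T$ lies between the left and right derivatives of $G^a_T$. So, up to end terms with bounded moments, $J_T$ is the renewal--reward sum of the $-X_i'(a)$. The same theorem gives the central limit theorem and the variance, with $D=\E[\bar X'(a)^2]/\E\ell_1$. Convexity dominates the difference quotients of $\bar X$ in $L^2$, which gives \eqref{eq:Dlimit}.
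\end{proof}

\subsection{The law of the zero mode}\label{sec:law}
For $a,b,\eps>0$, let $\cT_\eps$ be the variable \eqref{eq:T} under $\rP^{a/\eps}\otimes\rP^{b/\eps}$.

\begin{proposition}\label{prop:law}
As $\eps\to0$, the variables $\eps\log\cT_\eps$ are bounded in $L^2$, locally uniformly in $a,b>0$, and
\[
\eps\,\E\log\cT_\eps\longrightarrow\Phi(a,b):=\frac{k(a+b)}2+\E\sum_{i=1}^k\sqrt{\frac{(a-b)^2}4+ab\,x_i}\,.
\]
Moreover $\eps^{k(N-k)}\mathcal Z(a/\eps)\to C_{N,k}\,a^{k(N-k)}$ for a constant $C_{N,k}>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the limiting measure.} Put $\xi=\eps\log z$. By \eqref{eq:W}, the weight $e^{-W}$ converges almost everywhere to the indicator function of the polytope
\[
0\le\xi_k(k),\qquad\xi_1(N-k)\le a,\qquad\xi_i(j-1)\le\xi_i(j),\qquad\xi_{i+1}(j+1)\le\xi_i(j).
\]
For $\eps\le1$ it is dominated by a fixed function of $\xi$ that decays exponentially. So $\xi$ converges, with all its moments, to a uniform point of the polytope. This also gives the statement about $\mathcal Z$.

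When $a$ is an integer, the integer points of the polytope are the semistandard tableaux of rectangular shape $(a^k)$ with entries at most $N$. Here $\xi_i(j)$ counts the entries at most $j$ in row $i$. The weight $\eps\log y_{ij}$ becomes the number of entries $j$ in row $i$.

Up to an error $O(\eps)$, the variable $\eps\log\cT_\eps$ equals
\[
\cT_0=\max_I\,(\tilde p_I+p^*_I).
\]
Here $\tilde p_I$ is the largest total weight of $k$ disjoint paths in the network of $\widetilde V$, from the bottoms of columns $1,\dots,k$ to the tops of the columns in $I$. Similarly, $p^*_I$ is the largest total weight in the network of $V$, from the bottoms of the columns in $I$ to the tops of the last $k$ columns. Since $\cT_0$ is a Lipschitz function of $(\xi,\tilde\xi)$, we obtain the $L^2$ bound and the convergence $\eps\E\log\cT_\eps\to\E\cT_0$, for two independent uniform points.

\emph{Step 2: Greene's theorem.} Complete both networks to $k\times N$ rectangles by adding vertices of weight zero. We claim that, on the polytopes, this does not change $\tilde p_I$ or $p^*_I$.

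Consider $\tilde p_I$. In the added lower left triangle, disjointness forces the paths to go straight up. A path that enters the added upper right triangle stays there. Cutting each path as it leaves the original network gives a family in that network with the same weight. Its endpoints form a set $I'$ from which $I$ is reached by moves that are not crossings.

On the polytope, every term of \eqref{eq:W} has $\eps\log(\text{term})\le0$. Hence Lemma \ref{lem:chart}(4) gives $\tilde p_{I'}\le\tilde p_I$ in the limit $\eps\to0$. This proves the claim for $\tilde p_I$. The claim for $p^*_I$ follows by rotating the network through $180$ degrees, which preserves the polytope.

Thus $\cT_0$ is the $k$-path last passage value across a $2k\times N$ array. At integer points, this array records the concatenated row words of the two tableaux. By Greene's theorem \cite{Gre} (see \cite{NY} for the lattice path form),
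\[
\cT_0=\lambda_1+\dots+\lambda_k,
\]
where $\lambda$ is the shape of the plactic product of the two tableaux.

\emph{Step 3: the Littlewood--Richardson rule.} Take independent uniform tableaux of shapes $(m_1^k)$ and $(m_2^k)$. The probability that their product has shape $\lambda$ is proportional to $c^\lambda s_\lambda(1^N)$, where $c^\lambda$ is the Littlewood--Richardson coefficient \cite[Chapter 5]{Ful}.

For two rectangles with $k$ rows, this coefficient is known \cite{Oka}. It equals $1$ when $\lambda$ has at most $2k$ parts and
\[
\lambda_i+\lambda_{2k+1-i}=m_1+m_2\quad(1\le i\le k),\qquad\lambda_k\ge\max(m_1,m_2),
\]
and it vanishes otherwise.

Let $m_1=\lfloor na\rfloor$ and $m_2=\lfloor nb\rfloor$, and send $n\to\infty$. The rescaled tableaux become uniform on the polytopes. By Weyl's formula, $s_\lambda(1^N)$ is asymptotically proportional to $\prod_{i<j\le2k}(\lambda_i-\lambda_j)\prod_{i\le2k}\lambda_i^{N-2k}$. Write $\lambda_i/n=\frac{a+b}2+\mu_i$ for $i\le k$. The limiting density of $\mu$ is proportional to
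\[
\prod_{i<j}(\mu_i^2-\mu_j^2)^2\prod_{i=1}^k\mu_i\Big(\frac{(a+b)^2}4-\mu_i^2\Big)^{N-2k},\qquad\frac{|a-b|}2\le\mu_i\le\frac{a+b}2 .
\]
The substitution $\mu_i^2=(a-b)^2/4+ab\,x_i$ turns this density into \eqref{eq:jacobi}. Hence $\E\cT_0=\Phi(a,b)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cov}}\label{sec:proofcov}
Let $F^{a,\eps}_T=\eps F^{a/\eps}_{T/\eps^2}$, computed with the Brownian motions $\eps^{-1}B(\eps^2\,\cdot)$.

\begin{lemma}\label{lem:zero}
For fixed $T$, the variables $F^{a,\eps}_T$ are bounded in $L^2$ for small $\eps$, locally uniformly in $a>0$. Moreover,
\[
\limsup_{\eps\to0}\|F^{a,\eps}_T-G^a_T\|_2\le C,
\]
where $C$ does not depend on $T$ and is locally bounded in $a$.
\end{lemma}

\begin{proof}
After rescaling time, the kernel in \eqref{eq:FK} becomes
\[
Z_\eps(I,I')=\sum\eps^{-2m}\int e^{(B(\Gamma)-aJ(\Gamma))/\eps}\,dt_1\cdots dt_m .
\]
Let $0<\eta<a$. By \eqref{eq:moves}, we have $B(\Gamma)-aJ(\Gamma)\le G_T^{a-\eta}-\eta m/N+\eta N$. There are at most $k^m$ sequences of $m$ moves. So, for small $\eps$,
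\[
Z_\eps\le e^{(G_T^{a-\eta}+\eta N)/\eps}\sum_{m\ge0}\big(kT\eps^{-2}e^{-\eta/(N\eps)}\big)^m\le2e^{(G_T^{a-\eta}+\eta N)/\eps}.
\]
Restricting the integral to trajectories near a ground state gives $\liminf\eps\log Z_\eps\ge G^a_T$. Restricting it to one fixed sequence of moves gives $\eps\log Z_\eps\ge-C_T(1+\sup_{[0,T]}|B|)$. Therefore $\eps\log Z_\eps\to G^a_T$ in $L^2$.

By \eqref{eq:FK}, the variable $F^{a,\eps}_T$ differs from $\eps\log\sum_IZ_\eps(I,I')$ by at most the sum of the values of $\eps\max_{I_1,I_2}\log([I_1]/[I_2])$ at the initial and final times. These two terms have a law that does not depend on $T$. They are bounded in $L^2$ by Step 1 of the preceding proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cov}]
Let $a\ne b$, and put $\Phi_\eps=\eps\E\log\cT_\eps$. After rescaling, Proposition \ref{prop:cov} reads
\[
\Big|\Cov(F^{a,\eps}_T,F^{b,\eps}_T)-T\big((\partial_a+\partial_b)\Phi_\eps-k\big)\Big|\le\|\eps\log\cT_\eps\|\big(\|F^{a,\eps}_T\|+\|F^{b,\eps}_T\|\big).
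\]
Replace $(a,b)$ by $(a+s,b+s)$, integrate over $s\in[0,\delta]$, and let $\eps\to0$. Lemma \ref{lem:regen} gives $\|G_T^a\|=O(\sqrt T)$. Together with Proposition \ref{prop:law} and Lemma \ref{lem:zero}, this yields, for $T\ge1$,
\[
\int_0^\delta\Cov(G_T^{a+s},G_T^{b+s})\,ds=T\big(\Phi(a+\delta,b+\delta)-\Phi(a,b)-k\delta\big)+O(\sqrt T).
\]
Divide by $T$, let $T\to\infty$, and differentiate at $\delta=0$. Since $\mathcal C$ is continuous, we get
\[
\mathcal C(a,b)=(\partial_a+\partial_b)\Phi(a,b)-k,
\]
which is \eqref{eq:C}. Both sides are continuous, so the formula also holds at $a=b$.

For the mean, Proposition \ref{prop:cov} gives $\E F^{a,\eps}_T=T\,\partial_a\log\mathcal Z(a/\eps)$. The same argument shows that $\int_a^{a+\delta}\Lambda=k(N-k)\log(1+\delta/a)$. Hence $\Lambda(a)=k(N-k)/a$.
\end{proof}

\section{Diffusivity of the height function}\label{sec:D}

We now prove Theorem \ref{thm:main}. The exact formula is obtained in Section \ref{sec:exact} and its asymptotics in Section \ref{sec:asym}.

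\subsection{Proof of the central limit theorem and of \eqref{eq:D}}\label{sec:exact}
With $s=(a-b)/(a+b)$, formula \eqref{eq:C} becomes
\[
\mathcal C(a,b)=\E\sum_{i=1}^k\frac{x_i}{\sqrt{x_i+s^2(1-x_i)}} .
\]
For $0<x\le1$ we have
\[
0\le\frac1{s^2}\Big(\sqrt x-\frac{x}{\sqrt{x+s^2(1-x)}}\Big)\le\frac{1-x}{2\sqrt x},
\]
and the middle term converges to the right side as $s\to0$. The density \eqref{eq:jacobi} is bounded, so dominated convergence applies. As $s^2\sim(a-b)^2/(4a^2)$, the limit \eqref{eq:Dlimit} equals \eqref{eq:D}. Also $-\Lambda'(a)=k(N-k)/a^2$.

By Lemma \ref{lem:regen}, this proves the central limit theorem and the convergence of the variance for almost every $a$. By Brownian scaling, the model with cost $a$ on $[0,T]$ has the same law as the model with cost $a_0$ on $[0,Ta_0^2/a^2]$, up to a factor in the energy. So both statements hold for every $a>0$. \qed

\subsection{Proof of \eqref{eq:Dasym}}\label{sec:asym}
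In this subsection all implicit constants are absolute. Put $m=N-2k\ge0$ and $\phi(n)=\sqrt{n(n+m)}$, so that $\phi(k)=\sqrt{k(N-k)}$. Since $\sum_i\sqrt{x_i}\le k\le\phi(k)$, it suffices to prove the following.

\begin{proposition}
Uniformly in $k\ge1$ and $m\ge0$,
\[
\E\sum_{i=1}^kx_i^{-1/2}=\frac2\pi\,\phi(k)\big(\log k+O(1)\big).
\]
\end{proposition}

\begin{proof}
Let $P_n^{(\alpha,\beta)}$ be the Jacobi polynomials, evaluated at $1-2x$. The ensemble \eqref{eq:jacobi} is the orthogonal polynomial ensemble with weight $(1-x)^m$. Hence the left side is $\sum_{n<k}Q_n$, where
\[
Q_n=(2n+m+1)\int_0^1x^{-1/2}(1-x)^m\big(P_n^{(0,m)}\big)^2dx .
\]
Let $g(y)=\Gamma(y+\frac12)/\Gamma(y+1)$. The connection formula \cite[18.18.14]{DLMF} and the standard normalization of Jacobi polynomials give
\begin{gather*}
P_n^{(0,m)}=\frac1{\sqrt\pi}\sum_{\ell=0}^n\big(2\ell+m+\tfrac12\big)\,g(\ell+m)\,g\big(n+\ell+m+\tfrac12\big)\,g(n-\ell)\,P_\ell^{(-1/2,m)},\\
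\int_0^1x^{-1/2}(1-x)^m\big(P_\ell^{(-1/2,m)}\big)^2dx=\frac{g(\ell)}{(2\ell+m+\frac12)\,g(\ell+m)} .
\end{gather*}
By orthogonality,
\[
Q_n=\frac{2n+m+1}\pi\sum_{\ell=0}^nw_\ell\,g(n-\ell)^2,\qquad w_\ell=\big(2\ell+m+\tfrac12\big)\,g\big(n+\ell+m+\tfrac12\big)^2g(\ell)\,g(\ell+m).
\]

For $y\ge0$ we have $g(y)^2\asymp(y+1)^{-1}$, and more precisely $g(y)^2=(y+1)^{-1}+O((y+1)^{-2})$. For $\ell\ge n/2$ this gives
\[
w_\ell=\frac1{\phi(n+1)}\Big(1+O\Big(\frac{n-\ell+1}{n+1}\Big)\Big).
\]
These terms contribute $(\log(n+1)+O(1))/\phi(n+1)$ to the sum over $\ell$. For $\ell<n/2$ we have $w_\ell=O\big(((\ell+1)(n+m+1))^{-1/2}\big)$ and $g(n-\ell)^2=O(1/(n+1))$. These terms contribute $O(1/\phi(n+1))$.

Next, $2n+m+1=\phi(n+1)^2-\phi(n)^2$ and $\phi(n)/\phi(n+1)=1+O(1/(n+1))$. Therefore
\[
Q_n=\frac2\pi\big(\phi(n+1)-\phi(n)\big)\big(\log(n+1)+O(1)\big).
\]
Finally, $\phi(n)/\sqrt n$ is increasing, so for $n<k$
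\[
\phi(n+1)-\phi(n)=O\Big(\frac{\phi(n+1)}{n+1}\Big)=O\Big(\frac{\phi(k)}{\sqrt{k(n+1)}}\Big).
\]
It follows that $\sum_{n<k}\big(\phi(n+1)-\phi(n)\big)\log\frac k{n+1}=O(\phi(k))$. Summing the estimate for $Q_n$ over $n<k$ proves the proposition, and with it Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCY} G. Barraquand, I. Corwin and Z. Yang, Stationary measures for integrable polymers on a strip, \emph{Invent. Math.} 237 (2024).
\bibitem{BLD1} G. Barraquand and P. Le Doussal, A stationary model of non-intersecting directed polymers, \emph{J. Phys. A} 56 (2023).
\bibitem{BLD2} G. Barraquand and P. Le Doussal, Large time cumulants of the KPZ equation on an interval, arXiv:2504.18292.
\bibitem{BGHH} R. Basu, S. Ganguly, A. Hammond and M. Hegde, Interlacing and scaling exponents for the geodesic watermelon in last passage percolation, \emph{Comm. Math. Phys.} 393 (2022).
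\bibitem{Bir} G. Birkhoff, Extensions of Jentzsch's theorem, \emph{Trans. Amer. Math. Soc.} 85 (1957).
\bibitem{Bru} \'E. Brunet, Fluctuations of the winding number of a directed polymer in a random medium, \emph{Phys. Rev. E} 68 (2003).
\bibitem{CO} J. L. Cardy and S. Ostlund, Random symmetry-breaking fields and the XY model, \emph{Phys. Rev. B} 25 (1982).
\bibitem{CGS} I. Corwin, Y. Gu and E. Sorensen, Periodic Pitman transforms and jointly invariant measures, preprint (2024).
\bibitem{DVP} M. Duits and R. Van Peski, The Gamma-disordered Aztec diamond, preprint (2025).
\bibitem{EK} T. Emig and M. Kardar, Probability distributions of line lattices in random media from the 1D Bose gas, \emph{Nucl. Phys. B} 604 (2001).
\bibitem{Ful} W. Fulton, \emph{Young Tableaux}, Cambridge University Press, 1997.
\bibitem{Gre} C. Greene, An extension of Schensted's theorem, \emph{Adv. Math.} 14 (1974).
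\bibitem{GK1} Y. Gu and T. Komorowski, Effective diffusivities in periodic KPZ, preprint (2023).
\bibitem{GK2} Y. Gu and T. Komorowski, Some recent progress on the periodic KPZ equation, arXiv:2408.14174.
\bibitem{Gut} A. Gut, \emph{Stopped Random Walks}, second edition, Springer, 2009.
\bibitem{HF} T. Hwa and D. S. Fisher, Vortex glass phase and universal susceptibility variations in planar arrays of flux lines, \emph{Phys. Rev. Lett.} 72 (1994).
\bibitem{Kar} M. Kardar, Replica Bethe ansatz studies of two-dimensional interfaces with quenched random impurities, \emph{Nucl. Phys. B} 290 (1987).
\bibitem{Ken} R. Kenyon, Dominos and the Gaussian free field, \emph{Ann. Probab.} 29 (2001).
\bibitem{MR} B. R. Marsh and K. Rietsch, The B-model connection and mirror symmetry for Grassmannians, \emph{Adv. Math.} 366 (2020).
\bibitem{MSK} S. Mu, A. A. Saberi and M. Kardar, A spectral route to directed-polymer glasses, arXiv:2608.03730.
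\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, Chapter 18.
\bibitem{NY} M. Noumi and Y. Yamada, Tropical Robinson--Schensted--Knuth correspondence and birational Weyl group actions, \emph{Adv. Stud. Pure Math.} 40 (2004).
\bibitem{OY} N. O'Connell and M. Yor, Brownian analogues of Burke's theorem, \emph{Stochastic Process. Appl.} 96 (2001).
\bibitem{Oka} S. Okada, Applications of minor summation formulas to rectangular-shaped representations of classical groups, \emph{J. Algebra} 205 (1998).
\bibitem{Per} A. Perret, Z. Ristivojevic, P. Le Doussal, G. Schehr and K. J. Wiese, Super-rough glassy phase of the random field XY model in two dimensions, \emph{Phys. Rev. Lett.} 109 (2012).
\bibitem{Pos} A. Postnikov, Total positivity, Grassmannians, and networks, arXiv:math/0609764.
\bibitem{RB} H. Rieger and U. Blasum, Ground-state properties of solid-on-solid models with disordered substrates, \emph{Phys. Rev. B} 55 (1997).
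\bibitem{TD} J. Toner and D. P. DiVincenzo, Super-roughening: a new phase transition on the surfaces of crystals with quenched bulk disorder, \emph{Phys. Rev. B} 41 (1990).
\bibitem{ZLH} C. Zeng, P. L. Leath and T. Hwa, Thermodynamics of mesoscopic vortex systems in $1+1$ dimensions, \emph{Phys. Rev. Lett.} 83 (1999).
\bibitem{ZMS} C. Zeng, A. A. Middleton and Y. Shapir, Ground-state roughness of the disordered substrate and flux lines in $d=2$, \emph{Phys. Rev. Lett.} 77 (1996).
\end{thebibliography}

\end{document}
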